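\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Prob}{{\mathbb P}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\bE}{{\mathbf E}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Half}{{\mathbb H}}
\newcommand{\F}{{\cal F}}
\newcommand{\cZ}{{\cal Z}}
\newcommand{\cE}{{\cal E}}
\newcommand{\g}{{\mathsf g}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\p}{\partial}
\newcommand{\e}{\epsilon}

\begin{document}

\title{The Schramm-Loewner evolution in a random medium}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The natural parametrization allows one to weight an $SLE_\kappa$ path by a potential. We show that for every $\kappa<8$ the potential can be white noise of any strength. The resulting quenched measure is conformally covariant, has the domain Markov property, and is singular with respect to $SLE_\kappa$. For $\kappa=2$ we prove that it is the scaling limit of loop-erased random walk of mesh $\delta$ in an i.i.d.\ potential of strength of order $\delta^{1/4}$, and that this order is the exact threshold. At fixed strength, no model of self-avoiding lattice paths has $SLE_\kappa$, $\kappa<8$, as its quenched limit. This includes the self-avoiding walk, at any fugacity, on a supercritical percolation cluster.
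\end{abstract}

\section{Introduction}

Several critical planar lattice models produce paths whose scaling limit is a {\em Schramm-Loewner evolution ($SLE_\kappa$)}. The self-avoiding walk, which is the usual model of a polymer, is expected to be one of them, with $\kappa=8/3$ \cite{LSW2}. For $\kappa<8$ the limiting curve has dimension $d=1+\kappa/8$, and a lattice path of mesh $\delta$ should have about $\delta^{-d}$ steps. The continuum version of the number of steps is the {\em natural parametrization}. It was constructed in \cite{LS,LZ}, developed in \cite{LR1}, and identified with Minkowski content in \cite{LR2}. For loop-erased random walk (LERW), where $\kappa=2$, the rescaled number of steps converges to it \cite{LV}.

Length matters because the energy of a polymer is a sum over its monomers. Suppose the medium is impure, so that the sites carry independent energies $\omega_x$ and a path $\eta$ gets the extra weight $\exp\{\beta\sum_{x\in\eta}\omega_x\}$. For a frozen sample of the medium this defines the {\em quenched} measure. Let $\Prob$ be the law of $SLE_\kappa$, let $\mu$ be the occupation measure of the curve in its natural parametrization, and let $W$ be white noise. The formal continuum limit is
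\begin{equation}\label{formal}
 \exp\left\{\beta\int W\,d\mu\right\}\Prob(d\gamma).
\end{equation}
The integral has infinite variance, since $\mu$ is singular.

The average of $\omega$ over a macroscopic region has order $\delta$, so it changes the energy of the path by about $\beta\delta^{1-d}$. Since $d>1$, the Harris criterion \cite{H1} predicts that any fixed $\beta>0$ destroys the $SLE$ limit, and that the crossover occurs when $\beta$ has order $\delta^{d-1}$. The following work is closest to this question.

\begin{itemize}
\item For the self-avoiding walk, relevance of disorder was predicted in \cite{CK}, disputed in \cite{H2}, and re-examined in \cite{LDM}. Lacoin \cite{La} proved that the quenched and annealed connective constants differ on planar percolation clusters. That result does not describe the scaling limit.

\item Crossover limits are known for directed polymers \cite{AKQ} and several other models \cite{CSZ}. Weights like \eqref{formal} can be studied as random shifts of the noise \cite{Sh}, and this was done for planar Brownian motion in \cite{QRV}.

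\item The natural length of one $SLE$ curve has all moments \cite{RZ} and all exponential moments \cite{Zh}; see \cite{CLSX} for related bounds on LERW. To define \eqref{formal} one needs exponential moments for the overlap of two independent curves.

\item Ising interfaces with disorder in the field or in the couplings are studied in \cite{HPX,Pl,OAI}. There the medium acts on the spins and not on the length of the curve.
\end{itemize}

In this paper we construct \eqref{formal} and confirm the prediction. The main results are as follows.

\begin{itemize}
\item For all $\kappa<8$ and all $\beta$, the renormalized measure \eqref{formal} exists. It is conformally covariant and Markovian, and for $\beta\neq0$ it is singular with respect to $SLE_\kappa$ (Theorem \ref{construct}).

\item LERW in an i.i.d.\ potential of strength of order $\delta^{1/4}$ converges to this measure in the natural parametrization. In a weaker potential it converges to $SLE_2$ (Theorem \ref{crossover}).

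\item In a stronger potential the quenched limit freezes onto a single trace, however the fugacity is tuned. At fixed strength this holds for every nowhere rectifiable limit of every model of self-avoiding lattice paths (Theorem \ref{freeze}). In particular, the quenched self-avoiding walk in a random medium does not converge to $SLE_{8/3}$.
\end{itemize}

We do not prove that a limit exists at fixed strength, and we do not identify the law of the frozen trace. The crossover is proved for LERW only.

\subsection{Overview of the paper}

Section \ref{prelim} fixes notation and states the main estimate, Theorem \ref{key}. It bounds the Green's function of a slit domain near the slit, uniformly in time, for both $SLE$ and LERW. We deduce exponential moments of the overlap by Khas'minskii's method, treating the Green's function as a potential in the manner of \cite{LS,LV}. No multi-point Green's function is needed. Section \ref{medium} states the three theorems and carries out the construction. The main estimate is proved in Section \ref{bounds}. Section \ref{crosssec} proves the convergence of LERW. Section \ref{freezesec} proves freezing by an argument of the type used in \cite{IM,AW}, and can be read on its own.

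\section{Green's functions and overlaps}\label{prelim}

\subsection{$SLE$ and notation}

Fix $0<\kappa<8$ and put
\[ a=\frac2\kappa,\qquad d=1+\frac\kappa8,\qquad p=4a-1 .\]
Note that $2-d=p\kappa/8<p$. Unless we say otherwise, $D$ is a bounded domain containing $0$ whose boundary is an analytic Jordan curve, and $w_1,w_2\in\p D$ are distinct. Constants may depend on $\kappa,D,w_1,w_2$. We write $dA$ or $|\cdot|$ for area.

Let $\varphi:D\to\Half$ be conformal with $\varphi(w_1)=0$ and $\varphi(w_2)=\infty$. Let $\gamma$ be $SLE_\kappa$ in $D$ from $w_1$ to $w_2$, with law $\Prob$ and usual filtration $\F_t$. The Loewner maps of $\varphi\circ\gamma$ satisfy $\p_tg_t=a/(g_t+B_t)$, where $B$ is a standard Brownian motion. Let $D_t$ be the component of $D\setminus\gamma[0,t]$ with $w_2$ on its boundary. For $z\in D_t$ put
\[ Z_t(z)=X_t+iY_t=g_t(\varphi(z))+B_t,\qquad S_t=\frac{Y_t}{|Z_t|},\qquad \Upsilon_t=\frac{Y_t}{|Z_t'(z)|}.\]
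By the Koebe theorem, $\Upsilon_t(z)$ is within a factor of $2$ of $\Delta_t(z)=\dist(z,\p D_t)$. The Green's function is $G_t=\Upsilon_t^{d-2}S_t^p$. Outside $D_t$ we set $G_t=\Delta_t=0$.

Let $\mu(V)$ be the natural time spent in $V$, and let $\mu^\tau$ be the part of $\mu$ deposited from time $\tau$ on. We use these facts from \cite{LS,LZ,LR1,LR2}.
\begin{itemize}
\item Natural time is adapted, continuous and strictly increasing.
\item If $f$ is conformal, the natural measure of $f\circ\gamma$ is $f_*(|f'|^d\mu)$.
\item For every stopping time $\tau$,
\begin{equation}\label{mean}
 \E[\mu^\tau(V)\mid\F_\tau]=\int_VG_\tau\,dA .
\end{equation}
\end{itemize}

\subsection{Loop-erased random walk}

Here $\kappa=2$, $d=5/4$, and $\delta=1/n$ is small. The {\em cell} of $x\in\delta\Z^2$ is the closed square of side $\delta$ centered at $x$. We regard functions on $\delta\Z^2$ as constant on cells. Let $A$ be the component containing $0$ of the set of vertices whose cells lie in $D$. Its complement in $\delta\Z^2$ is connected.

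Consider the chordal LERW in $A$ between the boundary edges nearest to $w_1$ and $w_2$. Let $x_0,x_1,\ldots$ be its vertices in $A$, and let $b$ be the last one, which is deterministic. Let $\gamma^\delta$ be the curve that traverses each edge in time $c_*\delta^{5/4}$. Lawler and Viklund \cite[Theorem 1.1]{LV} proved that for a suitable $c_*$, $\gamma^\delta$ converges in law to $SLE_2$ in the natural parametrization. This means that the durations converge and the parametrized curves converge uniformly.

At time $j$ we deposit mass $c_*\delta^{5/4}$ uniformly on the cell of $x_j$. As before we call the resulting measure $\mu$, and $\mu^j$ is the part deposited at times $j,j+1,\ldots$. Let $\F_j=\sigma(x_0,\ldots,x_j)$, and let $A_j$ be the component of $A\setminus\{x_0,\ldots,x_{j-1}\}$ containing $b$. Given $\F_j$, the rest of the path is a LERW in $A_j$ starting at $x_j$. Let $\g_j$ be the random walk Green's function of $A_j$, and put
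\[ u_j(z)=\frac{\g_j(x_j,z)}{\g_j(x_j,b)},\qquad h_j(z)=\g_j(z,b),\qquad \Delta_j(z)=\dist(z,\delta\Z^2\setminus A_j).\]
These are zero after the path has ended. Define $S_j,\Upsilon_j$ as above, for the union of the cells of $A_j$.

We need the one-point estimate of Bene\v s, Lawler and Viklund in the following form. There are $c,\upsilon>0$ such that the density $G_j$ of $\E[\mu^j\mid\F_j]$ satisfies, at every vertex of $A_j$,
\begin{equation}\label{BLV}
 G_j=c\,\Upsilon_j^{-3/4}\,u_jh_j\left[S_j+O\left((\delta/\Delta_j)^\upsilon\right)\right].
\end{equation}
For an edge, this is what Theorems 1.3--1.5 of \cite{BLV} give when combined as in the proof of Theorem 1.2 there. That proof goes on to replace $u_jh_j$ by a multiple of $S_j^2$. This last step is the only one that needs a lower bound on $S_j$, and we omit it. The probability of a vertex is half the sum over its four edges. If $\Delta_j/\delta$ is bounded, \eqref{BLV} holds because $u_jh_j$ is the mean number of visits by the conditioned walk before loop erasure.

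\subsection{Exponential moments}

We treat the two models together, and for LERW no constant depends on $\delta$. Put $\Gamma_t=G_t$ for $SLE$, and $\Gamma_j=C\Delta_j^{-3/4}u_jh_j$ for LERW. With $C$ large, in both cases
\begin{equation}\label{G1}
 \E[\mu^\tau\mid\F_\tau]\le\Gamma_\tau\,dA .
\end{equation}
A {\em scale} is a number $r\le2\,{\rm diam}\,D$ that is an integer power of $2$. Let $L(r)=1+|\log r|$ and $V_t(r)=\{r/2<\Delta_t\le r\}$.

\begin{theorem}\label{key}
There are $\theta\in(2-d,1]$, $C<\infty$, and a nondecreasing adapted process $K_t\ge1$, whose final value $K$ has all moments finite, such that the following holds for all times $t$ and scales $r$. If $z\in V_t(r)$, then
\begin{equation}\label{G2}
 \Gamma_t(z)\le Cr^{d-2},\qquad
 \Gamma_t(z)\le\frac C{r^2}\int_{B(z,2r)\cap\{r/4<\Delta_t\le2r\}}\Gamma_t\,dA .
\end{equation}
For every Borel set $V$,
\begin{equation}\label{G3}
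 \int_{V\cap V_t(r)}\Gamma_t\,dA\le K_t\,L(r)\,r^d\left(\frac{|V|}{r^2}\right)^{1-\theta}.
\end{equation}
\end{theorem}

\begin{proof} See Section \ref{bounds}. \end{proof}

Since $\theta>2-d$, we can fix $s\in(1,d)$ with $\zeta:=(s+d-4+2\theta)/2>0$. For a measure $\nu$, let
\[ \|\nu\|_*=\sup_{z,\,r>0}r^{-s}\,\nu(B(z,r)). \]
For a function $f$ we write $\|f\|_*$ for the norm of $|f|\,dA$.

We use the {\em energy inequalities} \cite[VI.99, VI.105]{DM}. Suppose $H$ is an adapted increasing process, in continuous or discrete time, with $\E[H_\infty-H_{\tau-}\mid\F_\tau]\le\E[U\mid\F_\tau]$ for all stopping times $\tau$. Then $\|H_\infty\|_{L^m}\le m\|U\|_{L^m}$. If $U$ is a constant, then $\E[H_\infty^m]\le m!\,U^m$.

\begin{lemma}\label{potential}
For every Borel function $f$ and all $t$ and $\e>0$,
\begin{equation}\label{pot}
 \int_{\{\Delta_t\le\e\}}\Gamma_t\,|f|\,dA\le C\,K_t\,\|f\|_*\,\e^\zeta .
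\end{equation}
Moreover, $\|\mu\|_*$ has all moments finite.
\end{lemma}

\begin{proof}
By the second bound in \eqref{G2}, Fubini's theorem and \eqref{G3},
\[ \int_{V_t(r)}\Gamma_t|f|\,dA\le C\|f\|_*\,r^{s-2}\int_{\{r/4<\Delta_t\le2r\}}\Gamma_t\,dA
 \le CK_t\|f\|_*\,L(r)\,r^{2\zeta}. \]
Summing over $r\le2\e$ gives \eqref{pot}.

Now let $V$ be a disk of radius $\rho\le1$. Use the first bound in \eqref{G2} where $\Delta_t>\rho$, and \eqref{G3} elsewhere. Since $d-2+2\theta>0$,
\[ \int_V\Gamma_t\,dA\le C\rho^d+CK_t\sum_{r\le2\rho}L(r)\,r^d(\rho/r)^{2-2\theta}\le CK_t\,L(\rho)\,\rho^d .\]
By \eqref{G1} and the energy inequality, $\|\mu(V)\|_{L^m}\le C_mL(\rho)\rho^d$. Covering by dyadic squares gives
\[ \E\|\mu\|_*^m\le C_m\sum_{k\ge1}4^k\,k^m\,2^{-km(d-s)}, \]
which is finite for large $m$.
\end{proof}

\begin{proposition}\label{expmom}
Given $\lambda<\infty$ and $\e_0>0$, there are $M,N<\infty$ and an event $E$ with $\Prob(E)\ge1-\e_0$, on which $\|\mu\|_*\le M$, such that the following holds. If $f\ge0$, $\|f\|_*\le M$, and $\tau$ is a stopping time, then
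\[ \E\left[\exp\left\{\lambda\int f\,d\mu^\tau\right\}1_E\;\Big|\;\F_\tau\right]\le2^N .\]
For LERW this holds for all small $\delta$, with the same $M,N$.
\end{proposition}

\begin{proof}
Choose $M$ so that $K\le M$ and $\|\mu\|_*\le M$ with probability at least $1-\e_0/2$. Let $\rho=\inf\{t:K_t>M\}$. Given $\e>0$, let $\sigma_0=0$, and let $\sigma_{i+1}$ be the first time after $\sigma_i$ at which the path is at distance at least $\e$ from its position at time $\sigma_i$. Let $H^i$ be the integral of $f$ against the mass deposited during $[\sigma_i\vee\tau,\,\sigma_{i+1}\wedge\rho)$.

Suppose a stopping time $\tau'$ falls in this interval. The mass deposited in the rest of the interval stays within $2\e$ of the current tip, up to one cell. So it lies in $\{\Delta_{\tau'}\le3\e\}$, provided that $\delta\le\e$ in the lattice case. By \eqref{G1} and \eqref{pot}, its contribution to $H^i$ has conditional mean at most $CM^2\e^\zeta$. Fix $\e$ so that this is at most $1/(2\lambda)$. The energy inequality gives
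\[ \E\left[e^{\lambda H^i}\mid\F_{\sigma_i\vee\tau}\right]\le\sum_{m\ge0}2^{-m}=2 .\]

Choose $N$ with $\Prob\{\sigma_N<\infty\}\le\e_0/2$. This is possible because $\gamma$ is a continuous curve ending at $w_2$, and because the laws of $\gamma^\delta$ are tight. Let $E=\{K\le M,\ \|\mu\|_*\le M,\ \sigma_N=\infty\}$. On $E$ we have $\int f\,d\mu^\tau=\sum_{i<N}H^i$, and the claim follows by successive conditioning.
\end{proof}

Let $T_k$ replace a measure by its average density on each half-open dyadic square of side $2^{-k}$. On the lattice we average over the vertices in the square, and take $\delta$ much smaller than $2^{-k}$. Then $T_k$ is an orthogonal projection in $L^2$, and $\|T_k\nu\|_*\le C\|\nu\|_*$. Let $\mu'$ be the measure of an independent copy of the path, and condition on that copy. Proposition \ref{expmom} shows that for each $\lambda$ there are events $E$ of probability arbitrarily close to one with
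\begin{equation}\label{overlap}
 \sup_k\ \E^{\otimes2}\left[\exp\{\lambda\langle T_k\mu,T_k\mu'\rangle\};\,E\times E\right]<\infty .
\end{equation}
For LERW the bound is uniform in $\delta$, and it also holds with $T_k$ replaced by the identity.

\section{Paths in a random medium}\label{medium}

We write $\bP,\bE$ for probability and expectation over the medium.

\subsection{$SLE$ in white noise}

Let $W$ be white noise on $\mathbb C$, so that $W(f)$ is a centered Gaussian with variance $\|f\|^2=\int f^2dA$. We allow the strength $\beta$ to depend on the position, and put $\nu=\beta\mu$. Let $T$ be either $T_k$ or convolution with $\e^{-2}\chi(\cdot/\e)$, where $\chi$ is a bounded probability density of compact support. For a bounded measurable function $F$ of the path, let
\[ \cZ_T(F)=\E\left[F\exp\left\{W(T\nu)-\tfrac12\|T\nu\|^2\right\}\right].\]

The limit has a description that makes sense in every simply connected domain $D$, for locally bounded $\beta$. A {\em chaos for $(D,\beta)$} is a random measure $\cZ$ on paths, with integrable total mass and determined by the noise in $D$, such that
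\begin{equation}\label{fourier}
 \bE\left[\cZ(F)\,e^{iW(f)}\right]=e^{-\|f\|^2/2}\;\E\left[F\exp\left\{i\int f\beta\,d\mu\right\}\right]
\end{equation}
for all bounded $F$ and all bounded $f$ with compact support in $D$. There is at most one chaos, by uniqueness of Fourier transforms.

\begin{theorem}\label{construct}
Suppose $\kappa<8$, $D$ is as in Section \ref{prelim}, and $\beta$ is a bounded Borel function on $D$. Then the chaos $\cZ$ for $(D,\beta)$ exists, and $\cZ_T(F)\to\cZ(F)$ in $L^1(\bP)$ as $k\to\infty$ or $\e\downarrow0$. With probability one $\cZ(1)>0$. The quenched measure $Q=\cZ/\cZ(1)$ has the following properties.
\begin{itemize}
\item[(a)] The averaged measure $\bE[Q]$ is equivalent to $\Prob$. With probability one, the law of the trace under $Q$ has no atoms. If $\beta\neq0$ almost everywhere, then with probability one $Q$ is singular with respect to $\Prob$.
\item[(b)] Let $\Phi:D\to D'$ be conformal, and put $W'(f)=W(|\Phi'|\,f\circ\Phi)$ and $\beta'\circ\Phi=|\Phi'|^{1-d}\beta$. Then $\Phi_*\cZ$ is the chaos for $(D',\beta')$ in the white noise $W'$.
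\item[(c)] Let $\tau$ be a finite stopping time. For $\Prob$-almost every $\gamma[0,\tau]$, the chaos $\cZ_\tau$ for $(D_\tau,\beta)$, from $\gamma(\tau)$ to $w_2$, exists. Under $Q$, the conditional law of the rest of the path given $\gamma[0,\tau]$ is $\cZ_\tau/\cZ_\tau(1)$.
\end{itemize}
\end{theorem}

\begin{proof}
{\em Convergence.} Take $E$ as in \eqref{overlap} with $\lambda=2\sup\beta^2$. The measure $m_n=\E[1_E\,|\nu|^{\otimes n}]$ on $D^n$ satisfies
\[ \|T_k^{\otimes n}m_n\|^2=\E^{\otimes2}\left[\langle T_k|\nu|,T_k|\nu'|\rangle^n;E\times E\right]\le C\,n!\,2^{-n} \]
for all $k$. By martingale convergence, $m_n$ has an $L^2$ density obeying the same bound. Hence $\E[F1_E\,\nu^{\otimes n}]$ has a density $\psi_n$ with $\|\psi_n\|^2\le C\,n!\,2^{-n}\sup F^2$.

Let $I_n$ be the $n$-fold Wiener integral. Since $\|T\nu\|$ is bounded on $E$ for each $T$, we can expand the exponential to get
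\[ \cZ_T(F1_E)=\sum_{n\ge0}\frac1{n!}\,I_n(T^{\otimes n}\psi_n). \]
The operators $T$ are contractions of $L^2$ that converge strongly to the identity, and $\sum\|\psi_n\|^2/n!<\infty$. So the series converges in $L^2(\bP)$ to $\sum I_n(\psi_n)/n!$, which depends only on the noise in $D$. Also
\[ \bE\,|\cZ_T(F1_{E^c})|\le\Prob(E^c)\sup|F| .\]
Therefore $\cZ_T(F)$ converges in $L^1$ to a limit $\cZ(F)$ that does not depend on the regularization.

For $\cZ_{T_k}$, the identity \eqref{fourier} holds with $T_kf$ in place of $f$ inside the integral. We have $T_kf\to f$ almost everywhere. By \eqref{mean}, with probability one the convergence also holds $\mu$-almost everywhere. This gives \eqref{fourier} for $\cZ$.

{\em The shifted noise.} Identify noises and measures with their values on dyadic squares. Let $\Pi$ be the law of $(W+\nu,\gamma)$, where $W$ and $\gamma$ are independent. If the event $J$ depends only on squares of side $2^{-k}$, the Cameron-Martin formula gives $\Pi(J\times V)=\bE[1_J\cZ_{T_k}(V)]$. We may replace $k$ by any larger integer and pass to the limit. Thus $\Pi(J\times V)=\bE[1_J\cZ(V)]$ for all $J$. It follows that $\cZ(V)=\cZ(1)\,\Pi(V\mid W)$. This provides a version of $\cZ$ that is a measure, and
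\begin{equation}\label{planted}
 \Pi(dW,d\gamma)=\bP(dW)\,\cZ(d\gamma).
\end{equation}

{\em Positivity.} Expand $W$ in the Haar basis. The total mass of $|\nu|$ is bounded on $E$. So changing finitely many Haar coefficients multiplies $\cZ_{T_k}(E)$ by a factor that stays bounded away from $0$ and $\infty$ as $k\to\infty$. Hence $\{\limsup\cZ_{T_k}(E)>0\}$ is a tail event. Since $\bE\cZ(E)=\Prob(E)>0$, it has probability one.

{\em Proof of (a).} The first claim follows from $\bE\cZ=\Prob$ and positivity. The law of the trace under $\Prob$ has no atoms, by \eqref{mean} and because the trace has zero area. So we can partition the traces into sets $V_i$ of probability at most $\e$. By \eqref{overlap} and the Cauchy-Schwarz inequality,
\[ \sum_i\bE\left[\cZ(V_i\cap E)^2\right]=\lim_k\sum_i\E^{\otimes2}\left[e^{\langle T_k\nu,T_k\nu'\rangle};(V_i\cap E)^2\right]\le C\e^{1/2}.\]
Thus $\cZ$ restricted to $E$ gives no mass to any single trace. Now let $\Prob(E)\to1$.

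If $\beta\ne0$ almost everywhere, then $\nu$ is a nonzero singular measure, so $\|T_k\nu\|\to\infty$. Given $\gamma$, the sequence $W(T_k\nu)$ is a Brownian motion observed at the times $\|T_k\nu\|^2$. Hence $W(T_k\nu)-\frac12\|T_k\nu\|^2$ tends to $-\infty$ under $\bP\times\Prob$, and to $+\infty$ under $\Pi$. By \eqref{planted} and positivity, for almost every $W$ the set of paths on which it tends to $+\infty$ has $Q$-measure one and $\Prob$-measure zero.

{\em Proof of (b).} The natural measure of $\Phi\circ\gamma$ is $\tilde\mu=\Phi_*(|\Phi'|^d\mu)$, so
\[ \int|\Phi'|\,(f\circ\Phi)\,\beta\,d\mu=\int f\beta'\,d\tilde\mu .\]
Substitute this in \eqref{fourier}.

{\em Proof of (c).} Proposition \ref{expmom} holds conditionally on $\F_\tau$. So the construction above applies to $\mu^\tau$, and gives $\cZ_\tau$ with positive mass. By \eqref{mean} its kernels $\psi_n$ are carried by $D_\tau^n$. Thus $\cZ_\tau$ is a function of the noise on dyadic squares whose closures lie in $D_\tau$.

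Let $\nu^-=\beta(\mu-\mu^\tau)$. Under $\Pi$, given $\gamma[0,\tau]$, the field $W-\nu^-$ is an independent white noise plus $\beta\mu^\tau$. Apply \eqref{planted} to $\cZ_\tau$. It shows that the conditional law of the rest of the path, given $\gamma[0,\tau]$ and $W$, is the normalized $\cZ_\tau$ evaluated at $W-\nu^-$. But $W-\nu^-$ and $W$ agree on the squares inside $D_\tau$. Since $Q=\Pi(\cdot\mid W)$, the claim follows.
\end{proof}

\subsection{Intermediate disorder}

Let $\omega_x$, $x\in\delta\Z^2$, be i.i.d.\ with mean zero and variance one. Their law does not depend on $\delta$, and $\ell(t)=\log\bE e^{t\omega_x}$ is finite near $0$. For $\beta_\delta\ge0$ put
\[ \cZ^\delta(F)=\E\Big[F(\gamma^\delta)\prod_j\exp\{\beta_\delta\,\omega_{x_j}-\ell(\beta_\delta)\}\Big],\qquad Q^\delta=\cZ^\delta/\cZ^\delta(1).\]

\begin{theorem}\label{crossover}
Suppose $\beta_\delta/(c_*\delta^{1/4})\to\beta\in[0,\infty)$, and let $\cZ,Q$ be as in Theorem \ref{construct} with $\kappa=2$. Then $\cZ^\delta(F)\to\cZ(F)$ in distribution, jointly for any finite family of bounded continuous functions of the naturally parametrized curve. In particular, the random measures $Q^\delta$ converge in distribution to $Q$.
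\end{theorem}

\begin{proof} See Section \ref{crosssec}. \end{proof}

For $\beta=0$ the limit is $SLE_2$. For $\beta>0$ it is singular with respect to $SLE_2$.

\subsection{Stronger disorder}

We now allow any model. For each $\delta$ in a sequence tending to zero, let ${\cal M}^\delta$ be a deterministic finite measure on self-avoiding nearest-neighbor paths of $\delta\Z^2$ that lie in a fixed bounded set. Let $\xi_x\ge0$ be i.i.d., with a nondegenerate law that does not depend on $\delta$. For $0<\beta_\delta\le1$ put
\[ \cZ^\delta(V)=\sum_{\eta\in V}{\cal M}^\delta(\eta)\prod_{x\in\eta}\xi_x^{\beta_\delta}. \]
The $\xi_x$ may vanish. We assume that the probability that $\cZ^\delta$ is nonzero is bounded below. We condition on this event and let $Q^\delta$ be the normalized measure. A compact set is {\em nowhere of finite length} if it has infinite one-dimensional Hausdorff measure in every open set that it meets.

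\begin{theorem}\label{freeze}
$\;$
\begin{itemize}
\item[(a)] Let $\beta_\delta=1$. Suppose that the law of the trace under $Q^\delta$, in the Hausdorff metric, converges in distribution to a random measure $Q^*$. If $Q^*$ is carried by sets that are nowhere of finite length, then with probability one it is a point mass.
\item[(b)] Let $\beta_\delta/\delta^{1/4}\to\infty$, and give each edge the time $c_*\delta^{5/4}$. Suppose that $Q^\delta$ converges in distribution to a random measure $Q^*$ on parametrized curves. If $Q^*$ is carried by curves that spend positive time in every open set they meet, then with probability one the law of the trace under $Q^*$ is a point mass.
\end{itemize}
\end{theorem}

\begin{proof} See Section \ref{freezesec}. \end{proof}

\begin{corollary}
Consider the self-avoiding walk in $D$ from $w_1$ to $w_2$, with any deterministic fugacities depending on $\delta$. Place it in a fixed nondegenerate i.i.d.\ potential, or restrict it to the open sites of a Bernoulli percolation of density less than one for which a path exists with probability bounded below. Then its quenched law does not converge, even along a subsequence, to $SLE_\kappa$ for any $\kappa<8$, nor to any measure $Q$ of Theorem \ref{construct}. The same is true of LERW in the natural parametrization when $\delta^{1/4}\ll\beta_\delta\le1$, with any fugacities.
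\end{corollary}

\begin{proof}
Absorb the fugacity into ${\cal M}^\delta$, and take $\xi_x=e^{\omega_x}$ or $\xi_x\in\{0,1\}$. Every subarc of $SLE_\kappa$ has positive natural length. Since $\|\mu\|_*<\infty$ and $s>1$, the trace is nowhere of finite length. By Theorem \ref{construct}(a), these properties also hold under $Q$, and the trace under $Q$ is not deterministic.
\end{proof}

\section{Bounds on the Green's function}\label{bounds}

In this section we prove Theorem \ref{key}. Map the slit domain onto $\Half$, with the tip sent to $0$. The idea is that each dyadic half-annulus contributes a bounded amount to a weighted hyperbolic area. A martingale then shows that $V_t(r)$, apart from a negligible part, meets only logarithmically many half-annuli.

\subsection{The bound for $SLE$}

Both parts of \eqref{G2} follow from the Koebe theorem and Harnack's inequality, applied to $\arg Z_t$ and $\pi-\arg Z_t$. Choose $\theta\in(2-d,\,1\wedge p)$ and put $q=p/\theta>1$. By H\"older's inequality,
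\[ \int_{V\cap V_t(r)}G_t\,dA\le Cr^d\,N_t(r)^\theta\left(\frac{|V|}{r^2}\right)^{1-\theta},
 \qquad N_t(r)=\int_{V_t(r)}S_t^q\,\Upsilon_t^{-2}\,dA .\]
So it suffices to bound $N_t(r)$. The measure $\Upsilon_t^{-2}dA$ is hyperbolic area, and $Z_t$ carries it to $Y^{-2}dXdY$. Therefore
\begin{equation}\label{sector}
 \int_{\{R_1\le|Z_t|\le R_2\}}S_t^q\,\Upsilon_t^{-2}\,dA=\log\frac{R_2}{R_1}\int_0^\pi\sin^{q-2}x\,dx ,
\end{equation}
and the last integral is finite because $q>1$.

We use one of the standard local martingales of the Loewner flow (compare \cite{RS}). The Loewner equation gives
\[ d\log|Z_t|=\Big(a-\frac12\Big)\frac{X_t^2-Y_t^2}{|Z_t|^4}\,dt+\frac{X_t}{|Z_t|^2}\,dB_t, \]
\[ \p_t\log Y_t=-\frac a{|Z_t|^2},\qquad \p_t\log\Upsilon_t=-\frac{2aY_t^2}{|Z_t|^4}. \]
By It\^o's formula,
\[ M_t(z)=S_t^{p/2}\,Y_t^{-\alpha}\,\Upsilon_t^{\alpha'},\qquad \alpha=\frac{p^2}{8a}>0,\qquad\alpha'=\frac{p(p-2)}{16a}, \]
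is a positive local martingale as long as $z\in D_t$. Let $\Lambda_t$ be the larger of $1$ and the supremum of $r^3M_{t'}(z)/M_0(z)$ over all scales $r$, all $t'\le t$, and all $z\in D_{t'}\cap(r/16)\Z^2$. At scale $r$ there are $O(r^{-2})$ points, so the maximal inequality gives
\begin{equation}\label{Lambda}
 \Prob\{\Lambda_\infty>x\}\le C/x .
\end{equation}

The points of $V_t(r)$ with $S_t<r^2$ contribute at most a constant to $N_t(r)$. Let $z\in V_t(r)$ have $S_t(z)\ge r^2$, and let $z'$ be the nearest point of $(r/16)\Z^2$. The values of $S_t,Y_t,\Upsilon_t$ at $z$ and $z'$ are comparable. Since $\p D$ is analytic, $cr\le Y_0\le C/r$ at both points. Also $S_0\le1$ and $cr\le\Upsilon_t/\Upsilon_0\le1$. The inequality $M_t(z')\le\Lambda_t\,r^{-3}M_0(z')$ now gives, for a constant $C_1$,
\[ |Z_t(z)|\ge Y_t(z)\ge c\,\Lambda_t^{-1/\alpha}\,r^{C_1}. \]
In the other direction, $Y_t$ decreases, so $|Z_t(z)|\le Y_0(z)/r^2\le Cr^{-3}$. By \eqref{sector},
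\[ N_t(r)\le C\,[L(r)+\log\Lambda_t].\]
This proves \eqref{G3} with $K_t=C(1+\log\Lambda_t)$, which has all moments by \eqref{Lambda}.

\subsection{The bound for LERW}

Here we take $\theta=1$. The functions $u_j,h_j$ are harmonic in $A_j$ except at $x_j$ and $b$ respectively, and both of these vertices are adjacent to the complement. By Harnack's inequality, $u_j$ and $h_j$ vary by at most a bounded factor on $B(z,\Delta_j(z)/4)$. This gives the second part of \eqref{G2}. The next lemma replaces \eqref{sector}.

\begin{lemma}\label{hardy}
For all $j$ and $\lambda>0$,
\[ \sum_{z\in A_j:\ \lambda\le u_j/h_j<2\lambda}u_j(z)\,h_j(z)\,\frac{\delta^2}{\Delta_j(z)^2}\le C .\]
\end{lemma}

\begin{proof}
Let ${\cal L}$ be the identity minus the transition operator of simple random walk, and write $(\cdot,\cdot)$ for the inner product with respect to counting measure. The function $f=\min(u_j,\lambda h_j)$ is superharmonic in $A_j$ and vanishes outside. Since ${\cal L}h_j=1_{\{b\}}$ in $A_j$ and $u_j(b)=1$,
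\[ (f,{\cal L}f)\le\lambda\,(h_j,{\cal L}f)=\lambda f(b)\le\lambda. \]
We also have the Hardy inequality
\[ \sum_z f(z)^2\,\frac{\delta^2}{\Delta_j(z)^2}\le C\,(f,{\cal L}f).\]
To see this, remove from the plane all edges with both endpoints outside $A_j$. Their union is connected and unbounded, so the remaining components are simply connected. In a simply connected domain $\Omega$, $\int\tilde f^2\,\dist(\cdot,\p\Omega)^{-2}\le16\int|\nabla\tilde f|^2$ for all $\tilde f\in H^1_0(\Omega)$ \cite{An}. Apply this to the bilinear interpolation of $f$, which is at least $f(z)/4$ on the cell of $z$.

Finally, $f^2=\lambda^2h_j^2\ge\lambda u_jh_j/2$ on the set in the statement.
\end{proof}

The ball $B(z,\Delta_j(z)/4)$ meets a bounded number of the sets in Lemma \ref{hardy} with $\lambda$ a power of $2$. Hence
\begin{equation}\label{uh}
 u_jh_j\le C ,
\end{equation}
which is the first part of \eqref{G2}.

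For each $z$, $u_j(z)$ is a nonnegative supermartingale; this is the observable of \cite{LSW1}. Indeed, suppose $x_j\ne b$, and let $\g'$ be the Green's function of $A_j\setminus\{x_j\}$. The next vertex is a neighbor $y$ of $x_j$, chosen with probability proportional to $\g'(y,b)$. For $z\ne x_j$, a last-exit decomposition at $x_j$ gives
\[ \E[u_{j+1}(z)\mid\F_j]\le\frac{\sum_{y\sim x_j}\g'(y,z)}{\sum_{y\sim x_j}\g'(y,b)}=u_j(z). \]
In the remaining cases $u_{j+1}(z)=0$.

The set $V_j(r)$ is empty for $r<\delta$. For each scale $r\ge\delta$, choose $O(r^{-2})$ vertices of $A$ such that every vertex of $A$ is within $r/16$ of one of them. Let $\Lambda_j$ be the larger of $1$ and the supremum of $r^3u_i(z)/u_0(z)$ over these scales and vertices and over $i\le j$. Then \eqref{Lambda} holds again.

Because $\p D$ is smooth, a vertex with $\Delta_0\ge r/4$ is joined to the origin by a chain of $O(L(r))$ steps, each of which is a Harnack ball or an edge of $A$. Along an edge, a nonnegative superharmonic function changes by a factor of at most $4$. Using also $h_j\le h_0$, we find a constant $C_1$ such that on $V_j(r)$,
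\[ u_j\le\bar u:=C\Lambda_j\,r^{-C_1}u_0(0),\qquad h_j\le\bar h:=C\,r^{-C_1}h_0(0). \]

Let $N_j(r)$ be the sum of $u_jh_j\,\delta^2/\Delta_j^2$ over the vertices in $V_j(r)$. Those with $u_jh_j<r^2$ contribute at most a constant. At the others,
\[ r^2/\bar h^2\le u_j/h_j\le\bar u^2/r^2 .\]
By \eqref{uh} applied at the origin, the ratio of these two bounds is at most $C\Lambda_j^2r^{-4C_1-4}$. So Lemma \ref{hardy} gives $N_j(r)\le C[L(r)+\log\Lambda_j]$. Since $\int_{V_j(r)}\Gamma_j\,dA\le Cr^{5/4}N_j(r)$, we obtain \eqref{G3} with $K_j=C(1+\log\Lambda_j)$. This completes the proof of Theorem \ref{key}.

\section{Proof of Theorem \ref{crossover}}\label{crosssec}

Let $m$ be the density of $\mu$. It equals $c_*\delta^{-3/4}$ at the vertices of the walk and $0$ elsewhere. Write $\langle f,f'\rangle=\delta^2\sum ff'$. For two independent walks put
\[ I=\langle m,m'\rangle,\qquad I_k=\langle T_km,m'\rangle=\langle m,T_km'\rangle=\langle T_km,T_km'\rangle. \]
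We first show that the overlap is determined by the large-scale structure.

\begin{lemma}\label{smooth}
$\displaystyle\lim_{k\to\infty}\limsup_{\delta\downarrow0}\E^{\otimes2}\left[(I-I_k)^2\right]=0$.
\end{lemma}

\begin{proof}
Condition on the second walk, and let $f=m'-T_km'$. Then $\|f\|_*\le C\|\mu'\|_*$, and $f$ sums to zero on each dyadic square of side $2^{-k}$. We have $I-I_k=\sum_ja_j$, where $a_j=c_*\delta^{5/4}f(x_j)$. Let
\[ U_j=\E\Big[\sum_{i\ge j}a_i\;\Big|\;\F_j\Big]=\langle f,G_j\rangle .\]
Since $(\sum a_j)^2\le2\sum_ja_j\sum_{i\ge j}a_i$,
\begin{equation}\label{energy}
 \E\left[(I-I_k)^2\right]\le2\,\E\Big[\sum_ja_jU_j\Big]\le2\,\E\Big[\langle|f|,m\rangle\,\sup_j|U_j|\Big].
\end{equation}

Fix $\e>0$, take $2^{-k}\le\e/10$, and split $U_j$ according to the dyadic squares. A square containing a vertex with $\Delta_j\le\e$ lies in $\{\Delta_j\le2\e\}$. By \eqref{pot}, all such squares together contribute at most $CK\|\mu'\|_*\e^\zeta$.

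On any other square we use \eqref{BLV} and \eqref{uh}. By the distortion theorem and the difference estimate for positive harmonic functions, the logarithms of $\Upsilon_j,S_j,u_j,h_j$ oscillate by $O(2^{-k}/\e)$ there. Hence the oscillation of $G_j$ on the square is at most
\[ \e'=C\e^{-3/4}\left[2^{-k}/\e+(\delta/\e)^\upsilon\right].\]
Since $f$ sums to zero on each square, these squares contribute at most $C\e'\|\mu'\|_*$. Thus
\[ \sup_j|U_j|\le CK\|\mu'\|_*\,(\e^\zeta+\e').\]

By \eqref{pot} and the energy inequality, $\langle|f|,m\rangle$ has conditional $L^2$ norm at most $C\|\mu'\|_*$. Insert these bounds in \eqref{energy} and average over the second walk. Lemma \ref{potential} gives $\E^{\otimes2}[(I-I_k)^2]\le C(\e^\zeta+\e')$. Now let $\delta\downarrow0$, then $k\to\infty$, and then $\e\downarrow0$.
\end{proof}

For a function $f\ge0$ on the lattice, put
\[ W^\delta(f)=\delta\sum_x\omega_xf(x),\qquad \cE(f)=\exp\Big\{W^\delta(f)-\sum_x\ell(\delta f(x))\Big\}. \]
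Let $b_\delta=\beta_\delta/(c_*\delta^{1/4})$, so that $b_\delta\to\beta$. Then $\cZ^\delta(F)=\E[F\,\cE(b_\delta m)]$. We compare this with
\[ \cZ^\delta_k(F)=\E[F\,\cE(b_\delta T_km)]. \]

For $0\le t,t'\le\beta_\delta$ we have $\ell(t+t')-\ell(t)-\ell(t')=tt'[1+O(\beta_\delta)]$. So whenever $\delta f$ and $\delta f'$ take values in $[0,\beta_\delta]$,
\[ \bE[\cE(f)\,\cE(f')]=\exp\left\{[1+O(\beta_\delta)]\,\langle f,f'\rangle\right\}. \]
This applies to $b_\delta m$ and to $b_\delta T_km$.

Take $E$ as in \eqref{overlap}, with $\lambda=4\beta^2+4$. Expand the square of $\cZ^\delta(F1_E)-\cZ^\delta_k(F1_E)$ and average over the medium. We get four exponentials, integrated over $E\times E$, with signs $+,-,-,+$. The first has exponent $[1+O(\beta_\delta)]\,b_\delta^2I$, and the other three have exponents $[1+O(\beta_\delta)]\,b_\delta^2I_k$. By \eqref{overlap} and the Cauchy-Schwarz inequality,
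\[ \bE\left[\big(\cZ^\delta(F1_E)-\cZ_k^\delta(F1_E)\big)^2\right]\le C_{E,F}\left(\|I-I_k\|_{L^2}+\beta_\delta\right), \]
where the constant does not depend on $\delta$ or $k$. The event $E^c$ contributes at most $2\,\Prob(E^c)\sup|F|$ in $L^1$, and this can be made arbitrarily small. By Lemma \ref{smooth},
\begin{equation}\label{approx}
 \lim_{k\to\infty}\limsup_{\delta\downarrow0}\bE\,|\cZ^\delta(F)-\cZ_k^\delta(F)|=0 .
\end{equation}

It remains to let $\delta\downarrow0$ with $k$ fixed. The variable $\cZ_k^\delta(F)$ depends on the medium only through the values of $W^\delta$ on finitely many dyadic squares. By the central limit theorem these converge in law to the values of $W$. Independently, $\gamma^\delta$ converges in law to $\gamma$. Realize both convergences almost surely, on a product space. The natural measure of $\gamma$ does not charge the sides of the squares, by \eqref{mean}. Therefore
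\[ \cE(b_\delta T_km)\longrightarrow\exp\left\{W(\beta T_k\mu)-\tfrac12\|\beta T_k\mu\|^2\right\} \]
almost surely, where on the right $\mu$ is the natural measure of $\gamma$. Both sides are positive with mean one, so by Scheff\'e's lemma the convergence holds in $L^1$. Hence $\cZ_k^\delta(F)\to\cZ_{T_k}(F)$ in $L^1$ for every bounded continuous $F$.

Together with \eqref{approx} and Theorem \ref{construct}, this proves the joint convergence of the $\cZ^\delta(F)$. Since $\cZ(1)>0$, we can divide by the total mass. \qed

\section{Proof of Theorem \ref{freeze}}\label{freezesec}

Fix an open disk $B$. Let $V'$ be the set of paths with no vertex in $B$, and let $V_M$ be the set of paths with at least $M/(\delta\beta_\delta)$ vertices in $B$. We show that these two sets rarely have comparable weights. In the next proposition we do not condition on $\cZ^\delta\ne0$.

\begin{proposition}\label{imryma}
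For all $R>1$ and $\e>0$ there is $M<\infty$ such that, for all $\delta\le1$, $\beta_\delta\in(0,1]$ and ${\cal M}^\delta$,
\[ \bP\left\{\cZ^\delta(V')>0,\ \ R^{-1}\le\frac{\cZ^\delta(V_M)}{\cZ^\delta(V')}\le R\right\}\le\e .\]
\end{proposition}

\begin{proof}
Choose $0\le c_1<c<c_2$ with $\bP\{\xi_x\le c_1\}>0$ and $\bP\{\xi_x\ge c_2\}>0$. Call a site of $B$ {\em high} if $\xi_x>c$, and {\em low} otherwise. Call a path in $V_M$ {\em low} if it contains at least $M/(2\delta\beta_\delta)$ low sites. Every other path in $V_M$ contains at least that many high sites.

Let $X$ be the ratio in the statement. Split the event there into $E_+$ and $E_-$. On $E_+$ the low paths carry at least a fraction $1/(4R^2)$ of $\cZ^\delta(V_M)$, and on $E_-$ they carry less.

We define two Markov processes of environments, both starting from $\xi$.
\begin{itemize}
\item In $\xi^-(t)$, each high site is replaced at rate $\delta$ by an independent copy of $\xi_x$ conditioned to be at most $c_1$.
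\item In $\xi^+(t)$, each low site is replaced at rate $\delta$ by an independent copy conditioned to be at least $c_2$.
\end{itemize}
Neither process changes $\cZ^\delta(V')$. So $X$ is nonincreasing along the first and nondecreasing along the second. At time $t\le1$ the sites are still independent, and the law at each site has density $1+O(\delta t)$ with respect to the original law. There are $O(\delta^{-2})$ sites in $B$, so the $\chi^2$ divergence of the whole environment is $O(t^2)$. Hence
\begin{equation}\label{tv}
 \bP\{\xi^\pm(t)\in E_\pm\}\ge\bP(E_\pm)-Ct .
\end{equation}

Fix an integer $J\ge1$ and put $t_0=J^{-2}$. We claim the following for $M$ large, depending only on $J$, $R$ and the law of $\xi_x$. If $\xi^\pm(t)\in E_\pm$, then with conditional probability at least $1/2$, $X$ lies outside $[R^{-1},R]$ at time $t+t_0$.

First suppose $\xi^-(t)\in E_-$. By time $t+t_0$, each high site is replaced with probability at least $\delta t_0/2$, independently. A replacement multiplies its weight by at most $(c_1/c)^{\beta_\delta}\le1-\beta_\delta(1-c_1/c)$. So the conditional mean of $\cZ^\delta(V_M)$ at time $t+t_0$ is at most its present value times
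\[ \frac1{4R^2}+\exp\left\{-\frac{Mt_0}4\Big(1-\frac{c_1}c\Big)\right\}. \]
For large $M$ this is less than $1/(2R^2)$. By Markov's inequality, $X<R^{-1}$ at time $t+t_0$ with probability at least $1/2$.

Now suppose $\xi^+(t)\in E_+$. The number of sites replaced on a given low path by time $t+t_0$ is binomial, with mean at least $Mt_0/(4\beta_\delta)$. By Chebyshev's inequality it is at least $Mt_0/(8\beta_\delta)$, except with probability $16/(Mt_0)$. When this happens, the weight of the path is multiplied by at least $(c_2/c)^{Mt_0/8}$. By Markov's inequality, except with probability $32/(Mt_0)$, it happens for paths that carry at least half the weight of the low paths. In that case $X$ is multiplied by at least $(c_2/c)^{Mt_0/8}/(8R^2)$. This exceeds $R^2$ for large $M$, and the claim follows.

By monotonicity, $X$ cannot return to $[R^{-1},R]$ after leaving it. So the expected number of $i\in\{0,\ldots,J-1\}$ with $\xi^\pm(it_0)\in E_\pm$ is at most $2$. With \eqref{tv} this gives
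\[ \bP(E_\pm)\le\frac2J+CJt_0\le\frac{C'}J .\]
Now take $J$ large.
\end{proof}

To prove the theorem, realize the convergence of $Q^\delta$ to $Q^*$ almost surely. Let $B'$ be an open disk with closure in $B$. Let $q_1$ be the $Q^*$-probability that the trace meets $B'$, and let $q_2$ be the $Q^*$-probability that it avoids $\overline B$. The second event is open, so $\liminf Q^\delta(V')\ge q_2$. We claim that for every $M$,
\begin{equation}\label{port}
 \liminf_{\delta\downarrow0}Q^\delta(V_M)\ge q_1 .
\end{equation}

In case (a) we use Go\l\k ab's theorem: length in an open set is lower semicontinuous on continua in the Hausdorff metric \cite[Theorem 3.2]{DT}. Thus the continua with length greater than $M$ in $B'$ form an open set. By hypothesis this set has $Q^*$-measure $q_1$. For small $\delta$, every lattice path in it has at least $M/\delta$ vertices in $B$. This gives \eqref{port}.

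In case (b), the curves that spend time greater than $t$ in $B'$ form an open set, whose measure tends to $q_1$ as $t\downarrow0$. A lattice path in this set has at least $t\delta^{-5/4}/c_*$ vertices in $B$. For small $\delta$ this exceeds $M/(\delta\beta_\delta)$, and again \eqref{port} follows.

If $q_1$ and $q_2$ both exceed $1/R$, then $Q^\delta(V_M)/Q^\delta(V')$ lies in $[R^{-1},R]$ for all small $\delta$. We conditioned on an event whose probability is bounded below. So Proposition \ref{imryma} and Fatou's lemma show that $q_1$ and $q_2$ both exceed $1/R$ with probability at most $C\e$. Since $\e$ and $R$ are arbitrary, $q_1q_2=0$ with probability one.

This holds simultaneously for all pairs $B',B$ with rational centers and radii. If the support of the law of the trace contained two different compact sets, one of them would meet such a $B'$ while the other avoided $\overline B$. Both $q_1$ and $q_2$ would then be positive. Hence the law of the trace is a point mass. \qed

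\end{document}
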